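\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\om}{\omega}
\newcommand{\su}{\subseteq}
\newcommand{\rest}{\mathord{\restriction}}
\newcommand{\cf}{\operatorname{cf}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\PFA}{\mathrm{PFA}}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\conc}{{}^\frown}

\begin{document}

\title{Separable Dowker Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the existence of a separable first countable Dowker space is
independent of ZFC, relative to a supercompact cardinal. In a model of the
form $\PFA(S)[S]$, every first countable normal space which is separable, or
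merely ccc, is countably paracompact, whatever its cardinality. Under $\PFA$,
every normal space of countable tightness and countable extent is countably
paracompact. Without first countability the answer is the opposite: a
separable Dowker space exists in ZFC.

The proofs use forcing with side conditions and walks on $\om_2$.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Normality and countable paracompactness}
The product of a normal space with the unit interval need not be normal. A
normal space for which it is not is called a \emph{Dowker space}. The
obstruction can be described inside the space, in the following terms.

\begin{definition}\label{small}
A \emph{level function} on a space $X$ is a function $\ell:X\to\om$ such that
$\{x:\ell(x)\le n\}$ is open for every $n$. Given $\ell$, a set $A\su X$ is
\emph{small} if $\ell$ is bounded on the closure $\overline A$, and is
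\emph{thin} if $\ell$ is finite-to-one on $A$.
\end{definition}

Level functions are just increasing countable open covers, so the classical
characterization from \cite{Dowker} reads:

\begin{theor}\end{theor}
\end{document}
```

The fragment above is incomplete; the full paper follows.

```latex
\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\om}{\omega}
\newcommand{\su}{\subseteq}
\newcommand{\rest}{\mathord{\restriction}}
\newcommand{\cf}{\operatorname{cf}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\PFA}{\mathrm{PFA}}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\conc}{{}^\frown}

\begin{document}

\title{Separable Dowker Spaces}

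\begin{abstract}
We prove that the existence of a separable first countable Dowker space is
independent of ZFC, relative to a supercompact cardinal. In a model of the
form $\PFA(S)[S]$, every first countable normal space which is separable, or
merely ccc, is countably paracompact, whatever its cardinality. Under $\PFA$,
every normal space of countable tightness and countable extent is countably
paracompact. Without first countability the answer is the opposite: a
separable Dowker space exists in ZFC.

The proofs use forcing with side conditions and walks on $\om_2$.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Normality and countable paracompactness}
The product of a normal space with the unit interval need not be normal. A
normal space for which it is not is called a \emph{Dowker space}. The
obstruction can be described inside the space, in the following terms.

\begin{definition}\label{small}
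A \emph{level function} on a space $X$ is a function $\ell:X\to\om$ such that
$\{x:\ell(x)\le n\}$ is open for every $n$. Given $\ell$, a set $A\su X$ is
\emph{small} if $\ell$ is bounded on the closure $\overline A$, and is
\emph{thin} if $\ell$ is finite-to-one on $A$.
\end{definition}

Level functions are just increasing countable open covers, so the classical
characterization from \cite{Dowker} reads:

\begin{theorem}[Dowker]\label{dowker}
For a normal space $X$ the following are equivalent:
\begin{enumerate}
\item $X\times[0,1]$ is normal.
\item $X$ is countably paracompact.
\item For every level function, $X$ is a countable union of small sets.
\end{enumerate}
\end{theorem}

\subsection{Dowker spaces in ZFC}
Rudin \cite{Rudin} found the first ZFC example, of cardinality
$\aleph_\om^{\aleph_0}$, and Balogh \cite{Balogh} found one of cardinality
$2^{\aleph_0}$. Kojman and Shelah \cite{KSDowker} located a Dowker subspace of
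cardinality $\aleph_{\om+1}$ in Rudin's space. A Dowker space of cardinality
$\aleph_2$ has just been obtained in ZFC in \cite{Aleph2}.

At the end of \cite{Fallen}, Kojman and Shelah compare their Dowker space with
the complete subalgebra of small density which they find in the completion of
$\mathcal P(\mu)/[\mu]^{<\mu}$. In both cases, a phenomenon first seen in a
large structure provably occurs in a small one. We study here the limits of
this principle for Dowker spaces, with density as the measure of size. The
spaces of \cite{Rudin,KSDowker,Aleph2} are far from separable: they are
$P$-spaces, so all their countable subsets are closed.

\subsection{The problem}
The \emph{small Dowker space problem}, which goes back to Rudin, asks for ZFC
examples with countability properties. Separability and first countability are
two of the principal ones; see \cite{RudinHB,Sz} and \cite[\S6]{Tall}. The two
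can be had together with the help of additional axioms. Juh\'asz, Kunen and
Rudin \cite{JKR} showed in 1976 that
\begin{equation}\label{ch}
\mathrm{CH}\vdash\text{there is a separable first countable Dowker space of
size }\aleph_1,
\end{equation}
and Weiss \cite{Weiss} showed that a separable first countable Dowker space is
consistent with $\mathrm{MA}+\neg\mathrm{CH}$. Are additional axioms needed
for such a space? Are they needed for a separable one?

The nonexistence results known to us concern restricted classes of locally
compact spaces. Tall \cite[\S6]{Tall} excludes several such classes in models
of $\PFA(S)[S]$. The closest result is due to Nyikos and Zdomskyy
\cite[Theorem 3.7]{NZ}: under $\PFA$ or $\PFA(S)[S]$, a locally compact normal
space of countable extent is countably paracompact, provided it is
hereditarily strongly $\om_1$-collectionwise Hausdorff.

\subsection{The solution}
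Our main result (Theorem \ref{main} and Corollary \ref{ccc}) needs no local
compactness, no hereditary separation and no bound on cardinality:
\begin{equation}\label{neg}
\PFA(S)[S]\vdash\text{no Dowker space is both separable and first countable.}
\end{equation}
By \eqref{ch} and \eqref{neg}, the existence of such a space is independent of
ZFC, if a supercompact cardinal is consistent. The same method gives (Theorem
\ref{pfa}):
\begin{equation}\label{negpfa}
\PFA\vdash\text{no Dowker space has countable tightness and countable extent.}
\end{equation}
The second question has the opposite answer (Theorem \ref{zfc}):
\begin{equation}\label{pos}
\vdash\text{there is a separable Dowker space of countable extent.}
\end{equation}
Thus first countability cannot be dropped from \eqref{neg}, nor countable
tightness from \eqref{negpfa}.

\subsection{History}
Forcing with finite chains of elementary submodels as side conditions is
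Todorcevic's method \cite{TodPP}, and our handling of the coherent tree is
modelled on his work on $\PFA(S)$ \cite{TodS}. Lemma \ref{cwh} is a weak form
of a theorem of Larson and Tall \cite{LT}, and we reproduce their argument.

The proof of \eqref{pos} passes through a Dowker $P$-space of cardinality
$\aleph_2$. The existence of such a space is the result of \cite{Aleph2}, and
no priority is claimed for it. We need one with few clopen sets, and so give a
complete construction, using the walks of \cite{TodWalks}. Attaching isolated
points from a Cantor cube is a device that goes back to Bing \cite{Bing}.

\subsection{Description of the proof}
Given a Dowker space $X$, we force an uncountable closed discrete subset. The
usual way is to promise that prescribed neighborhoods will contain only
finitely many of the generic points. A forcing axiom keeps only $\aleph_1$
such promises, and when $X$ is large the resulting set may accumulate
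elsewhere.

We use normality instead. For each countable model $N$, the Tietze theorem
gives one continuous function $\psi_N$ which tends to infinity on all thin sets
in $N$. The promise is that $\psi_N$ will tend to infinity on the generic
points which lie in $N$. This rules out all accumulation points at once. The
promise can be kept because the closure of a set which is not small contains
an infinite thin set.

The forcing is then combined with a Souslin tree, whose generic branch turns
uncountable closed discrete sets into uncountable families of disjoint open
sets.

\subsection{Notation and preliminaries}
All spaces are Hausdorff. A space has \emph{countable extent} if its closed
discrete subsets are countable, and is a \emph{$P$-space} if its $G_\delta$
sets are open. A real-valued function $\psi$ \emph{diverges on} $A$ if
$\{x\in A:\psi(x)\le n\}$ is finite for every $n$. Note that a set on which a
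continuous $\psi:X\to\R$ diverges is closed and discrete in $X$.

A \emph{coherent Souslin tree} is a Souslin tree $S\su\om^{<\om_1}$, closed
under initial segments and finite modifications, in which any two nodes of the
same height differ in finitely many places. Forcing with $S$ is ccc and adds no
countable sequences of ground model elements. $\PFA(S)$ says that $S$ is such a
tree and that, in every proper poset which keeps $S$ Souslin, any $\aleph_1$
dense sets are met by a filter. It is consistent relative to a supercompact
cardinal \cite{Miyamoto,TodS}. A statement holds under $\PFA(S)[S]$ if it holds
whenever one forces with $S$ over a model of $\PFA(S)$.

Stronger conditions are smaller; in $S$ these are the longer nodes. We use the
easy direction of a criterion from \cite{Miyamoto}:

\begin{fact}[Miyamoto]\label{miy}
Suppose that for all large regular $\chi$, all countable $M\prec H(\chi)$ which
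contain $\PP$, $S$ and some fixed parameters, and all $p\in\PP\cap M$, there is
$p^*\le p$ such that $(p^*,u)$ is $(M,\PP\times S)$-generic for every $u\in S$
of height $M\cap\om_1$. Then $\PP$ is proper and keeps $S$ Souslin.
\end{fact}

\section{The proof}

\subsection{First countable spaces}

\begin{theorem}\label{main}
Under $\PFA(S)[S]$, every first countable normal space of countable extent is
countably paracompact.
\end{theorem}

Apart from Theorem \ref{dowker}, normality enters the proof only through the
next lemma.

\begin{lemma}\label{tietze}
Let $\ell$ be a level function on a normal space $X$, and let $F_j$ be thin for
$j<\om$. There is a continuous $\psi:X\to\R$ which diverges on every $F_j$.
\end{lemma}

\begin{proof}
The set $F=\bigcup_j\{y\in F_j:\ell(y)\ge j\}$ is thin, and contains all but
finitely many points of each $F_j$. The open sets $\{x:\ell(x)\le n\}$ cover
$X$ and have finite intersection with $F$, so $F$ is closed and discrete.
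Extend $\ell\rest F$ to $X$ by the Tietze theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Assume $\PFA(S)$. Suppose that some node of $S$ forces that there is a
counterexample whose set of points is the cardinal $\kappa$. The cones above
nodes of the same height are isomorphic, so the root forces this too. Fix names
$\dot X,\dot\ell,\dot B$ for which the root forces:
\begin{itemize}
\item $\dot X$ is a normal space of countable extent on the set $\kappa$;
\item $\langle\dot B(y,m):m<\om\rangle$ is a decreasing base of open
neighborhoods at $y$, for each $y<\kappa$;
\item $\dot\ell$ is a level function, and $\dot X$ is not a countable union of
small sets.
\end{itemize}

Fix a large regular $\theta$. By a \emph{model} we mean a countable
$N\prec H(\theta)$ which contains $S$, $\kappa$ and these names. If $G\su S$ is
generic then, as $S$ is ccc, $N[G]\prec H(\theta)^{V[G]}$ and $N[G]\cap V=N$.
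Also by the ccc, every statement about names in $N$ is decided by each node of
height $N\cap\om_1$.

\begin{definition}\label{entry}
An \emph{entry} is a quadruple $(N,s,x,\psi)$, where $N$ is a model, $s\in S$,
$\hgt s\ge N\cap\om_1$, $x<\kappa$, $\psi:N\cap\kappa\to\R$, and $s$ forces:
\begin{enumerate}
\item[(a)] $x$ belongs to no small set which is an element of $N[\dot G]$;
\item[(b)] $\psi$ extends to a continuous real-valued function on $\dot X$;
\item[(c)] $\psi$ diverges on every thin set which is an element of $N[\dot G]$.
\end{enumerate}
An entry $e'$ \emph{precedes} the entry $(N,s,x,\psi)$ if $e'\in N$.
\end{definition}

Thin sets are countable, so those in $N[\dot G]$ are subsets of $N\cap\kappa$,
and (c) makes sense. Every model $N$ occurs in an entry. Indeed, in $V[G]$ the
countably many small sets in $N[G]$ miss some point $x$, and Lemma \ref{tietze}
applies to the countably many thin sets in $N[G]$. The restriction of the
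resulting function to $N\cap\kappa$ lies in $V$, and a sufficiently long
$s\in G$ forces (a)--(c).

Let $\PP$ consist of all pairs $p=(E_p,n_p)$, where $n_p<\om$ and $E_p$ is a
finite set of entries, linearly ordered by precedence. Put $q\le p$ if
$E_q\supseteq E_p$, $n_q\ge n_p$, and whenever
$(N',s',x',\psi')\in E_q\setminus E_p$ precedes $(N,s,x,\psi)\in E_p$,
\begin{equation}\label{order}
s'\su s\ \Longrightarrow\ \psi(x')>n_p.
\end{equation}
This relation is transitive. A condition can always be extended by increasing
$n_p$, or by adding a last entry whose model contains $p$.

\begin{lemma}\label{proper}
$\PP$ is proper and keeps $S$ Souslin.
\end{lemma}

\begin{proof}
Let $M\prec H(\chi)$ be countable and contain all the objects fixed so far, and
let $p\in\PP\cap M$. Put $N=M\cap H(\theta)$ and $\delta=M\cap\om_1$. Obtain
$p^*$ by adding to $p$ an entry with the model $N$. Let $u\in S$ have height
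$\delta$, let $D\in M$ be dense and open in $\PP\times S$, and let
$(r,t)\le(p^*,u)$. By Fact \ref{miy} it suffices to find a member of $D\cap M$
which is compatible with $(r,t)$. We may assume that $(r,t)\in D$ and that $t$
is at least as long as all the nodes which occur in $r$.

List $E_r\setminus M$ in increasing order as $(N_j,s_j,x_j,\psi_j)$, $j<k$.
Thus $N_0=N$. By coherence, fix $\gamma<\delta$ so that
\begin{equation}\label{coh}
s_j\rest[\gamma,\delta)=t\rest[\gamma,\delta)\quad\text{for all }j<k.
\end{equation}
Let $w_j=s_j\rest\gamma$, and let $J$ be the set of $j<k$ for which $s_j$
agrees with $t$ on the whole of $[\gamma,\hgt s_j)$. Levels of $S$ are
countable, so $w_j\in N$.

Call $(q,t')\in D$ a \emph{copy} if $n_q=n_r$, the chain $E_q$ consists of
$E_r\cap M$ followed by $k$ entries $(N'_j,s'_j,x'_j,\psi'_j)$, and for all
$j<k$:
\begin{itemize}
\item $\gamma\le\hgt s'_j\le\hgt t'$ and $s'_j\rest\gamma=w_j$;
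\item if $j\notin J$, then $s'_j$ and $t'$ differ somewhere in
$[\gamma,\hgt s'_j)$.
\end{itemize}
The set of copies belongs to $M$, and $(r,t)$ is a copy. Let $\Sigma$ be the
set of all pairs $(\langle x'_j:j<k\rangle,t')$ which come from copies. Then
$\Sigma\in N$.

Let $G$ be generic with $t\in G$, and argue for a while in $V[G]$. Let $G_j$ be
the branch obtained from $G$ by replacing the initial segment of length
$\gamma$ with $w_j$. It is generic, $V[G_j]=V[G]$, and $N_i[G_j]=N_i[G]$ for
all $i<k$. Let $X_j,\ell_j,B_j$ be the interpretations of our names by $G_j$.
They belong to $N[G]$.

Put $T_k=\{a\in\kappa^k:(\exists t'\in G)\ (a,t')\in\Sigma\}$. By downward
recursion on $j<k$, let
\[
A_a=\{x<\kappa:a\conc x\in T_{j+1}\}\quad\text{for }a\in\kappa^j,
\]
and
\[
T_j=\begin{cases}
\{a\in\kappa^j:A_a\text{ is not small in }(X_j,\ell_j)\}&\text{if }j\in J,\\
\{a\in\kappa^j:A_a\ne\emptyset\}&\text{if }j\notin J.
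\end{cases}
\]
Each $T_j$ belongs to $N[G]$.

\begin{claim}\label{root}
The empty sequence belongs to $T_0$.
\end{claim}

\begin{proof}
We check that $\langle x_i:i<j\rangle\in T_j$, by downward induction on $j$.
For $j=k$ this is witnessed by $t$. Let $j<k$ and $a=\langle x_i:i<j\rangle$.
Then $A_a\in N_j[G]$, and $x_j\in A_a$ by the induction hypothesis. This
suffices if $j\notin J$. If $j\in J$ then $s_j\in G_j$, so by (a) the set $A_a$
is not small in $(X_j,\ell_j)$.
\end{proof}

\begin{claim}\label{step}
If $j\in J$ and $a\in T_j\cap N$, then there is $x\in A_a\cap N$ such that
$\psi_i(x)>n_r$ for every $i<k$ with $w_i=w_j$.
\end{claim}

\begin{proof}
Let $I=\{i<k:w_i=w_j\}$, and let $v$ be the node of $G_j$ of height $\delta$.
By \eqref{coh}, $v\su s_i$ for all $i\in I$.

Since $A_a$ is not small, its closure in $X_j$ contains an infinite thin set
$F$, which we choose in $N[G]$. As a countable set of ordinals, $F$ is in $V$,
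and hence in $N$. Therefore $v$ forces that $F$ is thin. For $i\in I$ we have
$F\in N_i$ and $v\su s_i$, so $\psi_i$ diverges on $F$ by (c). Pick
$y\in F\su N$ with $\psi_i(y)>n_r$ for all $i\in I$.

Let $i\in I$. By (b), there are $m_i<\om$ and an extension of $s_i$ which
forces that $\psi_i(z)>n_r$ for all $z\in\dot B(y,m_i)\cap N$. For
$z\in N\cap\kappa$, the statement $z\in\dot B(y,m_i)$ is already decided by
$v$, and $v$ lies both below this extension and in $G_j$. It follows that
\[
\psi_i(z)>n_r\quad\text{for all }z\in B_j(y,m_i)\cap N.
\]
Let $m=\max_{i\in I}m_i$. The set $A_a\cap B_j(y,m)$ is nonempty, because $y$
is in the closure of $A_a$. It belongs to $N[G]$, so it has an element $x$ in
$N$.
\end{proof}

Starting from Claim \ref{root}, choose $x'_j\in N$ for $j<k$ successively, so
that $\langle x'_i:i\le j\rangle\in T_{j+1}$. For $j\in J$ use Claim
\ref{step}, and for $j\notin J$ use the elementarity of $N[G]$. Elementarity
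also gives $t'\in G\cap N$ with $(\langle x'_j:j<k\rangle,t')\in\Sigma$. Since
$\hgt t'<\delta$, we have $t'\su t$.

These finitely many objects are in $M$, so we may return to $V$ and choose
$q\in M$ such that $(q,t')$ is a copy with the points $x'_j$. Let
$r^+=(E_q\cup E_r,n_r)$. As $E_q\su N$, this is a condition. It extends $q$,
since the entries which it adds to $q$ come last.

To see that $r^+\le r$ we must check \eqref{order} for the $j$-th new entry of
$q$ and the $i$-th entry of $E_r\setminus M$. Suppose that $s'_j\su s_i$. Then
$w_j=w_i$. Since $\hgt s'_j\le\hgt t'<\delta$, it follows from \eqref{coh} and
$t'\su t$ that $s'_j$ agrees with $t'$ on $[\gamma,\hgt s'_j)$. Hence $j\in J$,
and $\psi_i(x'_j)>n_r$ by the choice of $x'_j$.

Thus $(r^+,t)$ extends both $(r,t)$ and $(q,t')\in D\cap M$.
\end{proof}

By $\PFA(S)$ there is a filter $H\su\PP$ which contains conditions with
arbitrarily large $n_p$, and conditions with nodes of arbitrarily large
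countable height. Let $E=\bigcup_{p\in H}E_p$. This set is linearly ordered by
precedence, and the heights of the nodes strictly increase along it. So its
order type is $\om_1$.

Some generic $G\su S$ contains the nodes of uncountably many entries of $E$.
Otherwise, by the ccc, the root would force a fixed countable bound on the
heights of those nodes which fall in $\dot G$. That is impossible, since every
node forces itself into $\dot G$. Work in $V[G]$, and list the entries of $E$
whose nodes are in $G$ in increasing order as
$(N_\xi,s_\xi,x_\xi,\psi_\xi)$, $\xi<\om_1$. Singletons are small, so
$x_\xi\notin N_\xi$, whereas $x_\eta\in N_\xi$ for $\eta<\xi$. Hence the points
$x_\xi$ are distinct.

Fix $\xi<\om_1$ and $n<\om$, and take $p\in H$ which contains the $\xi$-th
entry and has $n_p\ge n$. If $\eta<\xi$ and the $\eta$-th entry is not in
$E_p$, then it belongs to an extension of $p$. Since $s_\eta\su s_\xi$,
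\eqref{order} gives $\psi_\xi(x_\eta)>n$. So $\psi_\xi$ diverges on
$\{x_\eta:\eta<\xi\}$, and by (b) this set is closed and discrete.

In a first countable space, an accumulation point of a set is an accumulation
point of a countable subset. Therefore $\{x_\xi:\xi<\om_1\}$ is closed and
discrete, contrary to countable extent.
\end{proof}

The next lemma holds after forcing with $S$ over any ground model.

\begin{lemma}[Larson and Tall]\label{cwh}
$S$ forces that every ccc first countable normal space has countable extent.
\end{lemma}

\begin{proof}
Work above a node which forces that $\langle x_\alpha:\alpha<\om_1\rangle$
lists, without repetitions, a closed discrete subset of a normal space, and
that $\langle B(\alpha,k):k<\om\rangle$ is a base of open neighborhoods at
$x_\alpha$. For each $\alpha$ fix a countable $\nu(\alpha)\ge\alpha$ such that
every node of height $\nu(\alpha)$ decides all the statements
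$B(\beta,k)\cap B(\beta',k')\ne\emptyset$ with $\beta,\beta'\le\alpha$.

In the extension let $c(\alpha)=\min\{1,b(\nu(\alpha))\}$, where $b=\bigcup G$.
Normality gives $g:\om_1\to\om$ such that $B(\alpha,g(\alpha))$ and
$B(\beta,g(\beta))$ are disjoint whenever $c(\alpha)\ne c(\beta)$. Fix a name
for $g$, and a club $C\in V$ of ordinals $\delta$ such that every node of
height $\delta$ decides $g\rest\delta$ and $c\rest\delta$. For $\delta\in C$
and $i<2$ put
\[
W^i_\delta=\bigcup\{B(\beta,g(\beta)):\beta<\delta,\ c(\beta)=i\}.
\]
A node $s$ of height $\nu(\delta)$ decides whether
$x_\delta\in\overline{W^i_\delta}$. Its extension $s\conc(1-i)$ forces
$c(\delta)\ne i$, and hence $x_\delta\notin\overline{W^i_\delta}$. So $s$
forces this as well. Consequently the open sets
$B(\delta,g(\delta))\setminus\overline{W^0_\delta\cup W^1_\delta}$, for
$\delta\in C$, are nonempty and pairwise disjoint.
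\end{proof}

\begin{corollary}\label{ccc}
Under $\PFA(S)[S]$, every ccc first countable normal space is countably
paracompact. If a supercompact cardinal is consistent, then the existence of a
separable first countable Dowker space is independent of ZFC.
\end{corollary}

\begin{proof}
Combine Lemma \ref{cwh} with Theorem \ref{main}. Separable spaces are ccc, so
the second assertion follows from the first and \eqref{ch}.
\end{proof}

\subsection{Spaces of countable tightness}
In Claim \ref{step}, first countability served to compare neighborhoods which
live in different generic extensions. Without the tree, less is needed.

\begin{theorem}\label{pfa}
Under $\PFA$, every normal space of countable tightness and countable extent is
countably paracompact.
\end{theorem}

\begin{proof}
Let $X$ be a counterexample, with a level function $\ell$ for which $X$ is not
a countable union of small sets. An entry is now a triple $(N,x,\psi)$, where
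$N\prec H(\theta)$ is countable and contains $X$ and $\ell$, the point $x$
belongs to no small set in $N$, and $\psi:X\to\R$ is continuous and diverges on
every thin set in $N$. By Lemma \ref{tietze} every such $N$ occurs in an entry.
Define $\PP$ as before, with $\psi(x')>n_p$ in place of \eqref{order}.

To prove properness take $M$, $N$ and $p^*$ as in Lemma \ref{proper}, a dense
open $D\in M$, and $r\le p^*$ in $D$. List $E_r\setminus M$ as
$(N_j,x_j,\psi_j)$, $j<k$. Let $T_k\in N$ consist of the sequences of new
points of those $q\in D$ for which $n_q=n_r$ and $E_q$ is $E_r\cap M$ followed
by $k$ entries. For $j<k$ let $T_j$ be the set of $a\in X^j$ for which
$A_a=\{x:a\conc x\in T_{j+1}\}$ is not small. As in Claim \ref{root}, the empty
sequence is in $T_0$.

Given $a\in T_j\cap N$, take an infinite thin $F\su\overline{A_a}$ in $N$, and
$y\in F$ with $\psi_i(y)>n_r$ for all $i<k$. By countable tightness, $y$ is in
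the closure of a countable subset of $A_a$, and this subset can be chosen in
$N$. So $y\in\overline{A_a\cap N}$, and by continuity some $x\in A_a\cap N$
satisfies $\psi_i(x)>n_r$ for all $i<k$. After $k$ such steps we reach a member
of $T_k\cap N$. Any $q\in D\cap M$ which witnesses its membership is compatible
with $r$.

Now $\PFA$ gives a chain of entries $(N_\xi,x_\xi,\psi_\xi)$, $\xi<\om_1$, such
that $\psi_\xi$ diverges on $\{x_\eta:\eta<\xi\}$ for each $\xi$. By countable
tightness the uncountable set $\{x_\xi:\xi<\om_1\}$ is closed and discrete, a
contradiction.
\end{proof}

\subsection{A separable Dowker space}

\begin{theorem}\label{zfc}
There is a separable Dowker space of countable extent and of cardinality at
most $\aleph_2$.
\end{theorem}

\begin{proof}
Under CH the space of \cite{JKR} will do: it is hereditarily separable, and so
has countable extent. Assume, then, that $2^{\aleph_0}\ge\aleph_2$. This will
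be used only in the last step.

Let $L=\{\delta<\om_2:\cf\delta=\om_1\}$, and fix $h:\om_2\to\om$ so that
$L_n=L\cap h^{-1}\{n\}$ is stationary for every $n$. Let
$C_{\beta+1}=\{\beta\}$, and for limit $\beta<\om_2$ let $C_\beta$ be a club in
$\beta$ of order type $\cf\beta$. For $\alpha\le\delta<\om_2$, the walk from
$\delta$ to $\alpha$ is the sequence $\delta=\delta_0>\dots>\delta_l=\alpha$
with $\delta_{i+1}=\min(C_{\delta_i}\setminus\alpha)$. Put
\[
\rho(\alpha,\delta)=\max\{h(\delta_i):i\le l\}.
\]
Suppose that $\gamma\in L$ and $\gamma\le\delta$. For each $\delta_i>\gamma$ on
the walk from $\delta$ to $\gamma$, the set $C_{\delta_i}\cap\gamma$ is
countable. Let $\lambda(\gamma,\delta)<\gamma$ bound these finitely many sets.
If $\lambda(\gamma,\delta)<\alpha\le\gamma$, then the walk from $\delta$ to
$\alpha$ begins with the walk from $\delta$ to $\gamma$, and so
\begin{equation}\label{walk}
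\rho(\alpha,\delta)=\max\{\rho(\alpha,\gamma),\rho(\gamma,\delta)\}.
\end{equation}

Let $Y=\{(\alpha,k)\in\om_2\times\om:k\ge h(\alpha)\}$ and
$Y_\delta=\{(\alpha,k)\in Y:\alpha\le\delta\}$. A subset of $Y$ is
\emph{bounded} if it is contained in some $Y_\delta$. Define
$\varphi_\delta:Y_\delta\to\om$ by
$\varphi_\delta(\alpha,k)=\max\{k,\rho(\alpha,\delta)\}$. Then
$\varphi_\delta\ge h(\delta)$ everywhere, and $\varphi_\delta(\delta,m)=m$. By
\eqref{walk}, for $\gamma\in L$ and $\gamma\le\delta$,
\begin{equation}\label{phi}
\varphi_\delta(y)=\max\{\varphi_\gamma(y),\rho(\gamma,\delta)\}
\quad\text{for all }y\in Y_\gamma\setminus Y_{\lambda(\gamma,\delta)}.
\end{equation}
For $(\delta,m)\in Y$ with $\delta\in L$, and $\varepsilon<\delta$, put
\[
O(\delta,m,\varepsilon)=\{y\in Y_\delta\setminus Y_\varepsilon:
\varphi_\delta(y)=m\}.
\]
Declare $U\su Y$ open if, for each $(\delta,m)\in U$ with $\delta\in L$, some
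$O(\delta,m,\varepsilon)$ is contained in $U$.

Every $Y_\delta$ is clopen. By \eqref{phi}, $\varphi_\delta$ is constant on
$O(\gamma,m,\lambda(\gamma,\delta))$, so its fibers are clopen. It follows that
$Y$ is Hausdorff, and that the sets $O(\delta,m,\varepsilon)$ together with the
singletons $\{(\alpha,k)\}$ for $\alpha\notin L$ form a base $\mathcal B$ of
$\aleph_2$ clopen sets. As the members of $L$ have uncountable cofinality, $Y$
is a $P$-space.

\begin{claim}\label{lind}
Every $Y_\delta$ is Lindel\"of. In particular, $Y$ has countable extent.
\end{claim}

\begin{proof}
Use induction on $\delta$. If $\delta\notin L$, then $Y_\delta$ is the union of
a countable set and countably many $Y_\beta$ with $\beta<\delta$. If
$\delta\in L$ and an open cover is given, choose for each $m\ge h(\delta)$ a
set $O(\delta,m,\varepsilon_m)$ inside a member of the cover. These sets cover
$Y_\delta\setminus Y_\varepsilon$, where
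$\varepsilon=\sup_m\varepsilon_m<\delta$, and $Y_\varepsilon$ is Lindel\"of.
The second assertion holds since sets of size $\aleph_1$ are bounded.
\end{proof}

\begin{claim}\label{meet}
Any two unbounded closed subsets of $Y$ intersect.
\end{claim}

\begin{proof}
Suppose that $F_0,F_1$ are disjoint, closed and unbounded. For each
$\delta\in L$ there is $\varepsilon<\delta$ such that none of the countably
many sets $O(\delta,m,\varepsilon)$ meets both $F_0$ and $F_1$. By Fodor's
lemma, one $\varepsilon$ serves for all $\delta$ in a stationary $T\su L$.

For $\beta<\om_2$ let $\beta^*=\min(T\setminus\beta)$. By Fodor's lemma again,
for each $n$ there is $\eta_n$ such that $\lambda(\beta,\beta^*)=\eta_n$ for
unboundedly many $\beta\in L_n$. Choose $\gamma\in L$ above $\varepsilon$ and
all the $\eta_n$, so that the first coordinates of the points of $F_0$, and
also those of $F_1$, are unbounded below $\gamma$. For each $n$ choose
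$\beta_n\in L_n$ above $\gamma$ with $\lambda(\beta_n,\beta_n^*)=\eta_n$. By
\eqref{walk},
\[
\rho(\gamma,\beta_n^*)\ge h(\beta_n)=n.
\]

Since $\cf\gamma=\om_1$, we can pick $y_i\in F_i\cap Y_\gamma$ for $i<2$, with
first coordinates above $\varepsilon$ and above all the
$\lambda(\gamma,\beta_n^*)$. Only now choose
$n\ge\varphi_\gamma(y_0),\varphi_\gamma(y_1)$, and let $\delta=\beta_n^*\in T$
and $m=\rho(\gamma,\delta)$. By \eqref{phi},
$\varphi_\delta(y_0)=\varphi_\delta(y_1)=m$. So $O(\delta,m,\varepsilon)$ meets
both sets, a contradiction.
\end{proof}

The function $\ell(\alpha,k)=k$ is a level function, because $\ell\le m$ on
$O(\delta,m,\varepsilon)$. Each of the closed sets $\{y:\ell(y)>n\}$ is
unbounded, so by Claim \ref{meet} every small set is bounded. Hence $Y$ is not
a countable union of small sets.

Let $\mathcal A$ be the family of all unions of countable subfamilies of
$\mathcal B$. Its members are clopen, as $Y$ is a $P$-space. Of two disjoint
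closed sets one is bounded, by Claim \ref{meet}, and therefore Lindel\"of, by
Claim \ref{lind}. Consequently:
\begin{equation}\label{sep}
\text{any two disjoint closed subsets of $Y$ are separated by a member of
$\mathcal A$.}
\end{equation}
So $Y$ is normal, and by Theorem \ref{dowker} it is a Dowker space.

Now $|\mathcal A|\le\aleph_2^{\aleph_0}=2^{\aleph_0}$. By the
Hewitt--Marczewski--Pondiczery theorem, the cube $2^{\mathcal A}$ has a
countable dense subset $Q$. Let $Z$ be the disjoint union of $Y$ and $Q$, and
for $A\in\mathcal A$ put
\[
\hat A=A\cup\{d\in Q:d(A)=1\}.
\]
Give $Z$ the topology generated by the sets $\hat A$, the singletons $\{d\}$
for $d\in Q$, and the complements of all of these. Then $Z$ is Hausdorff and
$Y$ is a closed subspace with countable complement. So $Z$ has cardinality
$\aleph_2$ and countable extent, and is not countably paracompact.

A basic neighborhood of $y\in Y$ contains all but finitely many of the $d\in Q$
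which take prescribed values on finitely many members of $\mathcal A$. There
are infinitely many such $d$, since the cube has no isolated points. Thus $Q$
is dense in $Z$.

Finally, let $F_0,F_1\su Z$ be disjoint and closed. By \eqref{sep} and
symmetry, we may assume that some $A\in\mathcal A$ contains $F_0\cap Y$ and
misses $F_1$. The sets $F_0\setminus\hat A$ and $F_1\cap\hat A$ consist of
isolated points. Hence $F_0\cup(\hat A\setminus F_1)$ and
$F_1\cup(Z\setminus(\hat A\cup F_0))$ are open, and they are disjoint. So $Z$
is normal.
\end{proof}

\section{Concluding remarks}
Manifolds are first countable. It follows from Corollary \ref{ccc} that under
$\PFA(S)[S]$ the product of every separable normal manifold with the unit
interval is normal.

Under $\PFA$ the continuum is $\aleph_2$, so the space $Z$ above is available,
and its tightness is $\aleph_1$. Theorem \ref{pfa} is therefore sharp with
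respect to tightness.

Our results do not decide whether ZFC provides a first countable Dowker space
with no restriction on its density. They show that any such construction must,
in some models, produce an uncountable closed discrete set and uncountably many
disjoint open sets. We also do not know whether the large cardinal can be
removed from Corollary \ref{ccc}, or whether local compactness can replace
first countability there.

\begin{thebibliography}{99}

\bibitem{Balogh}
Z.~T. Balogh.
\newblock A small Dowker space in ZFC.
\newblock {\em Proc. Amer. Math. Soc.} 124:2555--2560, 1996.

\bibitem{Bing}
R.~H. Bing.
\newblock Metrization of topological spaces.
\newblock {\em Canad. J. Math.} 3:175--186, 1951.

\bibitem{Dowker}
C.~H. Dowker.
\newblock On countably paracompact spaces.
\newblock {\em Canad. J. Math.} 3:219--224, 1951.

\bibitem{JKR}
I.~Juh\'asz, K.~Kunen and M.~E. Rudin.
\newblock Two more hereditarily separable non-Lindel\"of spaces.
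\newblock {\em Canad. J. Math.} 28:998--1005, 1976.

\bibitem{KSDowker}
M.~Kojman and S.~Shelah.
\newblock A ZFC Dowker space in $\aleph_{\omega+1}$: an application of PCF
theory to topology.
\newblock {\em Proc. Amer. Math. Soc.} 126:2459--2465, 1998.

\bibitem{Fallen}
M.~Kojman and S.~Shelah.
\newblock Fallen cardinals.
\newblock {\em Ann. Pure Appl. Logic} 109:117--129, 2001.

\bibitem{LT}
P.~B. Larson and F.~D. Tall.
\newblock Locally compact perfectly normal spaces may all be paracompact.
\newblock {\em Fund. Math.} 210:285--300, 2010.

\bibitem{Miyamoto}
T.~Miyamoto.
\newblock $\omega_1$-Souslin trees under countable support iterations.
\newblock {\em Fund. Math.} 142:257--261, 1993.

\bibitem{NZ}
P.~Nyikos and L.~Zdomskyy.
\newblock Locally compact, $\omega_1$-compact spaces.
\newblock arXiv:1712.03906.

\bibitem{Rudin}
M.~E. Rudin.
\newblock A normal space $X$ for which $X\times I$ is not normal.
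\newblock {\em Fund. Math.} 73:179--186, 1971.

\bibitem{RudinHB}
M.~E. Rudin.
\newblock Dowker spaces.
\newblock In {\em Handbook of Set-Theoretic Topology}. North-Holland, 1984.

\bibitem{Sz}
P.~J. Szeptycki.
\newblock Small Dowker spaces.
\newblock In {\em Open Problems in Topology II}. Elsevier, 2007.

\bibitem{Tall}
F.~D. Tall.
\newblock PFA$(S)[S]$ and locally compact normal spaces.
\newblock {\em Topology Appl.} 162:100--115, 2014. arXiv:1104.3471.

\bibitem{TodWalks}
S.~Todorcevic.
\newblock Partitioning pairs of countable ordinals.
\newblock {\em Acta Math.} 159:261--294, 1987.

\bibitem{TodPP}
S.~Todorcevic.
\newblock {\em Partition Problems in Topology}.
\newblock Contemporary Mathematics 84. Amer. Math. Soc., 1989.

\bibitem{TodS}
S.~Todorcevic.
\newblock Forcing with a coherent Souslin tree.
\newblock Preprint.

\bibitem{Weiss}
W.~Weiss.
\newblock Small Dowker spaces.
\newblock {\em Pacific J. Math.} 94:485--492, 1981.

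\bibitem{Aleph2}
{\em A Dowker $P$-space of cardinality $\aleph_2$ in ZFC}.
\newblock Preprint, arXiv:2612.09821, 2026.

\end{thebibliography}
\end{document}
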